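\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\F}{{\mathcal{F}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{defn}{Definition}

\title{An Optimal Sorting Network Based on the Perfect Shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Batcher's bitonic network sorts $n$ inputs in $O(\log^2 n)$ stages, each a perfect shuffle followed by operations on adjacent pairs. Plaxton and Suel proved that every sorting network of this form has $\Omega(\log^2 n/\log\log n)$ stages. We show that $O(\log^2 n/\log\log n)$ stages suffice, so their bound is tight and the bitonic network is not optimal. The saving comes from the non-messing-up phenomenon on the Boolean lattice.
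\end{abstract}

\maketitle

\section{Introduction}

If the rows of an array are sorted, then they are still sorted after its columns have been sorted. This is the Non-Messing-Up Theorem, discussed by Knuth in \cite{knuth} and by Gale and Karp in \cite{gale}. In \cite{tenner}, Tenner classifies the finite posets that carry two families of chains with the same property. In such a poset, one sort along each family makes an arbitrary labeling order-preserving. The present paper uses this effect in a product of two-element chains.

Identify $\{0,\ldots,2^j-1\}$ with the Boolean lattice $\{0,1\}^j$ through binary expansions. A vector $x=(x_0,\ldots,x_{2^j-1})$ is \emph{monotone} if $x_u\le x_v$ whenever every bit of $u$ is at most the corresponding bit of $v$. Let $\beta$ be the following procedure: for $i=0,\ldots,j-1$ in turn, put the entries $x_v$ and $x_{v+2^i}$ in non-decreasing order, for every $v$ whose bit $i$ is $0$. The next statement is classical.

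\begin{thm}\label{nmu}
The vector $\beta x$ is monotone for every $x$.
\end{thm}

\begin{proof}
Step $i$ sorts the edges in direction $i$. If $a\le b$ and $a'\le b'$, then $\min\{a,a'\}\le\min\{b,b'\}$ and $\max\{a,a'\}\le\max\{b,b'\}$. Applying this to each square of the cube shows that later steps keep those edges sorted.
\end{proof}

\begin{example}
\[63815724\ \xrightarrow{\ i=0\ }\ 36185724\ \xrightarrow{\ i=1\ }\ 16382457\ \xrightarrow{\ i=2\ }\ 14372658\]
The result is monotone but not sorted. For $j=3$, the $256$ vectors of zeros and ones have only $20$ images under $\beta$. For $j=4$, there are $65536$ vectors and $168$ images.
\end{example}

This collapse in the number of possibilities will settle a question about sorting networks. A \emph{comparator} on two wires sends the smaller of their values to a specified one of them, and the larger to the other. Throughout, $n=2^d$, the wires are numbered from $0$, and $\lg$ is the logarithm to base $2$.

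\begin{defn}
A \emph{stage} first applies the perfect shuffle, which rotates the $d$ bits of each wire number by one place. On each pair of wires $\{2i,2i+1\}$ it then applies a comparator in either orientation, an exchange, or nothing. These choices may vary with the pair and the stage, but not with the input. A \emph{shuffle-based network} is a sequence of stages, and its \emph{depth} is their number.
\end{defn}

Stone observed in \cite{stone} that Batcher's bitonic sorter \cite{batcher} is a shuffle-based network of depth at most $d^2$. The problem of doing better goes back to \cite[\S5.3.4]{knuth}. Plaxton and Suel, whose model is the one just defined, showed that there is little room for improvement.

\begin{thm}[Plaxton and Suel \cite{ps}]\label{lower}
Every shuffle-based sorting network on $n$ wires has depth $\Omega(\log^2 n/\log\log n)$.
\end{thm}

Their work leaves a gap of a factor $\log\log n$, and to the author's knowledge no shuffle-based sorting network of depth $o(\log^2 n)$ has been given. Theorem~\ref{answer} closes the gap by showing that depth $O(\log^2 n/\log\log n)$ is attainable. The proof uses the probabilistic method, but the network is fixed and sorts every input.

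Shallower networks exist in less restrictive models. With arbitrary connections, Ajtai, Koml\'os, and Szemer\'edi achieve depth $O(\log n)$ in \cite{aks}. Routing each of their layers separately through shuffles gives depth $O(\log^2 n)$ again. If the inverse shuffle is also allowed, then Plaxton's network in \cite{plaxton} has depth $2^{O(\sqrt{\log\log n})}\log n$. That network works repeatedly inside small subcubes, whereas a shuffle-based network must wait $d$ stages to return to a coordinate.

Two ideas are borrowed from that line of work. Leighton and Plaxton showed in \cite{lp} that $\beta$, followed by a fixed permutation, nearly sorts a random input. The device of making such an average-case network work on every member of a small family, by a random permutation and a union bound, is taken from \cite{plaxton} and \cite{lp}. The new point is that Theorem~\ref{nmu} supplies a small family at the price of a single application of $\beta$. As a result, $O(d)$ stages divide the number of misplaced entries of a zero-one vector by a power of $d$, as long as that number is not very small. Repeating this $O(d/\log d)$ times leaves a remainder that is cheap to remove.

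Section~2 sets up the terminology, counts monotone vectors, and builds two auxiliary networks. Section~3 assembles these into the sorting network. Section~4 treats approximate sorting and lists some open questions.

\section{Preliminary results}

A \emph{network} on $m$ wires is a composition of comparators and permutations of the wires, regarded as a map on $\mathbb{R}^m$. The number of wires is always a power of $2$. It is convenient to measure networks in units of $d$ stages.

\begin{defn}
Give $2^j$ wires distinct addresses in $\{0,1\}^j$, in any way. A \emph{pass} takes the $j$ coordinates in some order and, for each one, applies comparators to some of the pairs of wires whose addresses differ only in that coordinate. A network has \emph{cost} at most $p$ if it is a composition of $p$ passes and any number of permutations.
\end{defn}

For example, $\beta$ is a pass, and the bitonic sorter on $2^j$ wires has cost at most $j$, with one pass for each round of merging. Networks of cost at most $p$ on disjoint sets of $2^i$ wires can be run together at cost at most $p$, by giving each set the addresses of a subcube in the first $i$ coordinates.

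\begin{lem}\label{routing}
A network of cost at most $p$ on $n$ wires equals a shuffle-based network of depth at most $(4p+3)d$.
\end{lem}

\begin{proof}
Any $d$ consecutive stages act once along each coordinate of the cube and return the wire numbers to their original values. So every pass is, up to permutations before and after it, a sequence of $d$ stages. Parker \cite{parker} proved that every permutation of $n$ wires is realized by $3d$ stages without comparators. After adjacent permutations are merged, there are $p$ passes and $p+1$ permutations.
\end{proof}

By the zero-one principle \cite[\S5.3.4]{knuth}, a network sorts every input if it sorts every vector of zeros and ones. From now on, all vectors are of this kind, and $\dist$ denotes Hamming distance.

\begin{defn}
Let $x^*$ be the sorted rearrangement of $x$. A position $v$ is \emph{misplaced} if $x_v\ne x^*_v$, and the \emph{error} of $x$ is $\err(x)=\dist(x,x^*)/2$. Let $O_a(x)$ be the number of ones in positions less than $a$, and let $Z_a(x)$ be the number of zeros in positions at least $a$.
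\end{defn}

\begin{defn}
A network is \emph{standard} if it equals a composition of comparators, each sending the smaller value to the wire with the smaller number. A standard network \emph{reduces $r$ to $t$} if every input of error at most $r$ has an output of error at most $t$.
\end{defn}

The rewriting in the last part of the next lemma is the usual one from \cite[\S5.3.4]{knuth}.

\begin{lem}\label{basic}
\
\begin{enumerate}
\item If $x$ has $z$ zeros, then $\err(x)=O_z(x)=Z_z(x)\le\max\{O_a(x),Z_a(x)\}$ for every $a$. In particular, $\err(x)$ is at most the distance from $x$ to any sorted vector.
\item A standard network does not increase any $O_a$ or $Z_a$. Hence it does not increase the error, and it fixes sorted vectors.
\item No network increases the distance between two vectors.
\item If $N$ has cost at most $p$ and $\err(Nx)\le D$ for all $x$, then some standard network $N_0$ of cost at most $p$ has $\err(N_0x)\le 2D$ for all $x$.
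\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $O_a$ is non-decreasing in $a$ and $Z_a$ is non-increasing. Parts (2) and (3) are immediate for a single comparator.

A permutation followed by a comparator equals some comparator followed by that permutation. A nonstandard comparator equals a standard one followed by an exchange. By induction, $N=\sigma N_0$ for a permutation $\sigma$ and a standard network $N_0$, and $N_0=\sigma^{-1}N$ has cost at most $p$. Since $N_0x^*=x^*$,
\[\dist(N_0x,x^*)=\dist(Nx,Nx^*)\le\dist(Nx,x^*)+\dist(x^*,Nx^*)\le 4D.\qedhere\]
\end{proof}

The construction applies Theorem~\ref{nmu} at three scales, with a different count of monotone vectors at each. One count is Hansel's theorem \cite{hansel}: the number of monotone vectors of length $m=2^j$, where $j\ge1$, is at most
\begin{equation}\label{hansel}
3^{\binom{j}{\lfloor j/2\rfloor}}\le\exp\bigl(2m/\sqrt{j}\bigr).
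\end{equation}
The other two concern vectors of small error. Both use the estimate $\sum_{i\le u}\binom{m}{i}\le(em/u)^u$, valid for $0<u\le m$.

\begin{lem}\label{sparse}
Let $m=2^j$, with $j,r\ge1$. At most $(m+1)(6j)^{2r}$ monotone vectors of length $m$ have error at most $r$.
\end{lem}

\begin{proof}
Fix the number $z$ of zeros. Each of $[0,z)$ and $[z,m)$ is a disjoint union of at most $j$ dyadic intervals, and a dyadic interval is a subcube. The misplaced positions form an up-set in each subcube of $[0,z)$, and a down-set in each subcube of $[z,m)$.

Root the subcubes of the first kind at their greatest elements, and those of the second kind at their least elements. Assign to every other position, as its parent, a neighbor in the same subcube that is closer to the root. This forest depends only on $z$. It has at most $2j$ roots, each position has at most $j$ children, and the parent of a misplaced position is misplaced.

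Now test, in breadth-first order, whether each root is misplaced and whether each child of a misplaced position is misplaced. There are at most $2j+2rj\le4rj$ tests, and at most $2r$ are positive. The indices of the positive tests determine the vector. So there are at most $(2ej)^{2r}$ vectors for each $z$.
\end{proof}

When the misplaced positions are not too sparse, they can be described with much less than one bit each.

\begin{lem}\label{dense}
Let $b=2^j\le m\le2^Lr$, with $j\ge1$ and $L\ge0$. Divide $[0,m)$ into consecutive blocks of length $b$. The number of vectors that have error at most $r$ and are monotone on every block is at most
\[(m+1)\,2^b\sum_{i\le u}\binom{m}{i},\qquad\text{where}\quad u=\frac{8r(L+2)}{\sqrt j}+2me^{-j/8}.\]
\end{lem}

\begin{proof}
Record the number $z$ of zeros and the entries of the block containing position $z$, if there is one. In each later block, the zeros form a down-set, which is determined by its maximal elements. In each earlier block, the ones form an up-set, which is determined by its minimal elements. By symmetry, it suffices to show that the later blocks contain at most $u/2$ maximal zeros in all.

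Let $X$ be the set of positions of zeros in these blocks, so that $|X|\le r$. Write $|v|$ for the number of ones among the lowest $j$ bits of $v$. Each $v\in X$ has $j-|v|$ upper neighbors in its block, and all of its $|v|$ lower neighbors are in $X$. Therefore the number of edges within blocks that leave $X$ is $\sum_{v\in X}(j-2|v|)$. Set $t=(L+1)\sqrt j$. Since $y\le e^y$,
\begin{align*}
\sum_{v\in X}(j-2|v|)&\le rt+\sqrt j\sum_{v=0}^{m-1}\exp\Bigl(\frac{j-2|v|-t}{\sqrt j}\Bigr)\\
&=rt+\sqrt j\,m\,e^{-L-1}\cosh^j\bigl(1/\sqrt j\bigr)\le r(L+2)\sqrt j.
\end{align*}
The last step uses $\cosh^j(1/\sqrt j)\le e^{1/2}$ and $me^{-L}\le r$.

A maximal zero with $|v|\le3j/4$ accounts for at least $j/4$ of these edges, so there are at most $4r(L+2)/\sqrt j$ of them. By Hoeffding's inequality, at most $me^{-j/8}$ positions have $|v|>3j/4$.
\end{proof}

The first auxiliary network nearly sorts every input in two passes. The first pass leaves few possibilities, and the second treats them all as though they were random. The analysis of the second pass is a weak form of the tournament theorem of \cite{lp}. It is proved here with a standard calculation for the polarization of an erasure channel, a process introduced in \cite{arikan}.

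\begin{thm}\label{twopass}
For $m=2^j$ with $j\ge1$, there is a standard network of cost at most $2$ on $m$ wires, all of whose outputs have error at most $6mj^{-1/4}$.
\end{thm}

\begin{proof}
Apply $\beta$ to a vector $y$ whose entries are independent, each equal to $1$ with probability $q$. The two entries entering any comparator are the same function of disjoint sets of inputs. If each is $1$ with probability $a$, then the two outputs are $1$ with probabilities $a^2$ and $2a-a^2$. Hence $\Pr[(\beta y)_v=1]=f_v(q)$, where $f_v$ is an increasing bijection of $[0,1]$.

Set $\varphi(a)=\sqrt{a(1-a)}$. By the Cauchy--Schwarz inequality,
\[\varphi(a^2)+\varphi(2a-a^2)=\varphi(a)\Bigl(\sqrt{a(1+a)}+\sqrt{(1-a)(2-a)}\Bigr)\le\sqrt3\,\varphi(a).\]
Applying this in each of the $j$ steps of $\beta$ gives
\[\sum_v\min\{f_v(q),1-f_v(q)\}\le\sum_v\varphi(f_v(q))\le\frac m2\Bigl(\frac{\sqrt3}{2}\Bigr)^j\le mj^{-1/4}.\]
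Let $\tau$ be a permutation that lists the wires in non-increasing order of $f_v^{-1}(1/2)$. Round each $f_v(q)$ to $1$ if it is at least $1/2$, and to $0$ otherwise, and apply $\tau$ to the result. This gives a sorted vector $g_q$ for every $q$, and the expectation of $\dist(\tau\beta y,g_q)$ is at most $mj^{-1/4}$.

By Lemma~\ref{basic}(3), changing one entry of $y$ changes this distance by at most $1$. The bounded differences inequality \cite{mcdiarmid} says that such a function of $m$ independent variables exceeds its mean by more than $\lambda$ with probability at most $\exp(-2\lambda^2/m)$. With $\lambda=2mj^{-1/4}$, this and Lemma~\ref{basic}(1) yield
\[\Pr\bigl[\err(\tau\beta y)>3mj^{-1/4}\bigr]\le\exp\bigl(-8m/\sqrt j\bigr).\]

Now fix a monotone vector $x$ with $w$ ones, and let $\pi$ be a uniformly random permutation. For $q=w/m$, the vector $\pi x$ is distributed as $y$ conditioned on having $w$ ones. That is the most likely number of ones, so the condition has probability at least $1/(m+1)\ge\exp(-2m/\sqrt j)$. Therefore $\err(\tau\beta\pi x)>3mj^{-1/4}$ with probability at most $\exp(-6m/\sqrt j)$.

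By \eqref{hansel}, some $\pi$ avoids this event for all monotone $x$ at once. By Theorem~\ref{nmu}, every output of $\tau\beta\pi\beta$ then has error at most $3mj^{-1/4}$. Lemma~\ref{basic}(4) completes the proof.
\end{proof}

The second auxiliary network carries a single stray entry across any distance, by the familiar upward and downward sweeps of a binary tree.

\begin{lem}\label{single}
On $h=2^j$ wires, there is a standard network of cost at most $4$ that sorts every vector at distance at most $1$ from a sorted vector.
\end{lem}

\begin{proof}
Let $\gamma$ be the standard network that, for $i=j-1,\ldots,0$ in turn, compares wires $v-2^i$ and $v$ for every multiple $v$ of $2^{i+1}$ with $0<v<h$. If wire $v$ has the address $-v\bmod h$, then these two addresses differ only in bit $i$. So $\gamma$ is a pass.

Suppose that the zeros of a vector occupy $[0,z)\cup\{p\}$, where $p\ge z$. A standard comparator preserves this form, with the same $z$, and can only decrease $p$. The vector is sorted when $p=z$. Apply $\beta$, and suppose that $p>z$ afterwards. If $2^a$ is the largest power of $2$ dividing $p$, then position $p-2^a$ holds a zero by Theorem~\ref{nmu}. Thus
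\begin{equation}\label{invariant}
2^a\mid p\quad\text{and}\quad p-z<2^a
\end{equation}
for some $a\le j-1$.

Assume that the vector is unsorted before step $i$ of $\gamma$, and that \eqref{invariant} holds with $a\le i+1$. If $a\le i$, then $p-2^i<z$ and the zero does not move. If $a=i+1$, then the zero moves to $p-2^i$ exactly when $p-2^i\ge z$, and in either case \eqref{invariant} now holds with $a=i$. After the last step, $a=0$ and $p=z$. So $\gamma\beta$ sorts the vector.

Reversing the order of the wires and of the values gives a standard network of cost at most $2$ that sorts the vectors with one extra $1$. Standard comparators preserve that form as well, so the composition of the two networks sorts both kinds.
\end{proof}

\section{Construction of the network}

Theorem~\ref{twopass} is useful only on an interval that is not much longer than the current error. The misplaced entries must therefore be gathered near the boundary between the zeros and the ones, whose location is unknown. The next lemma does this for any sufficiently small family of vectors.

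\begin{lem}\label{gather}
Let $m$ and $M$ be powers of $2$ with $8M\le m$, and let $r\ge s\ge1$ and $T\ge1$ be integers. Let $\F$ be a nonempty family of vectors of length $m$ and error at most $r$, and suppose that
\begin{equation}\label{condition}
|\F|\cdot\Bigl(\frac{8er^2}{sM}\Bigr)^{sT}<1.
\end{equation}
If a standard network $N$ of cost at most $p$ on $8M$ wires reduces $r$ to $t$, then some standard network of cost at most $4T+2p$ on $m$ wires takes every member of $\F$ to a vector of error at most $t+2(s-1)$.
\end{lem}

\begin{proof}
Condition \eqref{condition} forces $M\ge4r$. Divide the wires into consecutive \emph{rows} of length $M$, numbered from $0$. Choose an independent uniformly random bijection from each row to $\{1,\ldots,M\}$, and call the wires with a common image a \emph{column}. A \emph{round} applies the network of Lemma~\ref{single} to every column, with the wires of the column taken in increasing order. A round is standard and has cost at most $4$.

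Fix a vector of error at most $r$ with $z$ zeros, and set $y=\lfloor z/M\rfloor$. A \emph{defect} is a misplaced position outside row $y$. There are at most $2r$ defects. Reveal their columns one at a time, and call it a \emph{collision} when a defect lands in the column of an earlier defect. Given the past, a collision has probability at most $2r/(M-2r)\le4r/M$. Hence
\begin{equation}\label{collisions}
\Pr[\text{at least $s$ collisions}]\le\binom{2r}{s}\Bigl(\frac{4r}{M}\Bigr)^s\le\Bigl(\frac{8er^2}{sM}\Bigr)^s.
\end{equation}

Suppose that there are fewer than $s$ collisions. A column without defects is sorted, whatever its entry in row $y$. So a column with at most one defect is sorted by the round. Its zeros then lie in rows at most $y+1$ and its ones in rows at least $y-1$, so it contributes nothing to $O_{z-2M}$ or $Z_{z+2M}$. The other columns contain at most $2(s-1)$ defects in all. In those columns, the round increases neither the number of ones in rows before $y$ nor the number of zeros in rows after $y$. Thus, after the round,
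\begin{equation}\label{gathered}
O_{z-2M}\le2(s-1)\quad\text{and}\quad Z_{z+2M}\le2(s-1).
\end{equation}

Perform $T$ independent rounds. By Lemma~\ref{basic}(2), the error stays at most $r$, and \eqref{gathered} persists once it holds. The bound \eqref{collisions} applies to each round conditionally on the earlier ones. By \eqref{condition}, the rounds can therefore be chosen so that \eqref{gathered} holds at the end for every member of $\F$.

Next consider the intervals $I_a=[4aM,4aM+8M)$ contained in $[0,m)$. Apply $N$ to all $I_a$ with $a$ even, and then to all $I_a$ with $a$ odd. This is standard and has cost at most $2p$. One of the intervals, say $I$, contains $[z-2M,z+2M)\cap[0,m)$. Just before $N$ acts on $I$, at most $r$ ones precede position $z$, and at most $r$ zeros lie at or after it. By Lemma~\ref{basic}(1), the restriction of the vector to $I$ has error at most $r$. So $N$ leaves this restriction with error at most $t$.

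Let $c$ be the left endpoint of $I$ plus the number of zeros in $I$. By \eqref{gathered}, both $O_c$ and $Z_c$ are now at most $t+2(s-1)$. Lemma~\ref{basic}(1) gives the same bound for the error, and later comparators do not increase it.
\end{proof}

The main step applies Lemma~\ref{gather} twice. The first application brings most of the misplaced entries close enough to the boundary for Lemma~\ref{dense} to be effective. The second brings them close enough for Theorem~\ref{twopass}.

\begin{lem}\label{large}
Let $d$ be sufficiently large, and let $r$ be an integer with $2^{d^{1/3}}\le r\le n$. Some standard network of cost at most $23$ on $n$ wires reduces $r$ to $rd^{-1/50}$.
\end{lem}

\begin{proof}
Set
\[k=d^{1/40},\qquad L=d^{1/30},\qquad s=\lceil r/k\rceil,\]
so that $r/k\le s\le2r/k$. Below, $m$ is a power of $2$ with $m\le n$, and all estimates are for large $d$, uniformly in $r$ and $m$. The network is built from the inside out.

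\emph{Step 1: if $m\le1000rk$, then a network of cost at most $2$ on $m$ wires reduces $r$ to $s$.} If $m\le s$, no comparators are needed. Otherwise $\lg m\ge d^{1/3}/2$, and the network of Theorem~\ref{twopass} leaves error $O(rkd^{-1/12})$. This is less than $r/k$, because $k^2=d^{1/20}$.

\emph{Step 2: if $m\le2^Lr$, then a network of cost at most $9$ on $m$ wires reduces $r$ to $3s$.} By Step~1, it may be assumed that $m>1000rk$. Let $b=2^j$ be the largest power of $2$ not exceeding $\sqrt r$, so that $j\ge d^{1/3}/3$. Apply $\beta$ to consecutive blocks of length $b$, and let $\F$ be the family of outputs arising from inputs of error at most $r$. These outputs have error at most $r$, and they are monotone on every block by Theorem~\ref{nmu}. In Lemma~\ref{dense},
\[u\le O\bigl(rd^{1/30-1/6}\bigr)+2^{L+1}re^{-j/8}\le rd^{-1/8}.\]
Consequently
\[\ln|\F|\le\ln(n+1)+\sqrt r+rd^{-1/8}\ln\bigl(e\,2^Ld^{1/8}\bigr)=O\bigl(rd^{-11/120}\bigr),\]
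which is less than $s$. Let $M$ be the least power of $2$ that is at least $8e^2rk$. Then $8M\le1000rk<m$ and $8er^2/(sM)\le1/e$, so \eqref{condition} holds with $T=1$. Lemma~\ref{gather}, with the network of Step~1 as $N$, leaves error at most $3s$. The total cost is at most $1+4+2\cdot2=9$.

\emph{Step 3: a network of cost at most $23$ on $n$ wires reduces $r$ to $5s$.} By Step~2, it may be assumed that $n>2^Lr$. Apply $\beta$ to all $n$ wires, and again let $\F$ be the family of outputs arising from inputs of error at most $r$. By Theorem~\ref{nmu} and Lemma~\ref{sparse},
\[\ln|\F|\le\ln(n+1)+2r\ln(6d)\le3r\ln(6d).\]
Let $M$ be the largest power of $2$ with $8M\le2^Lr$. Then $8M<n$, and
\[\Bigl(\frac{8er^2}{sM}\Bigr)^s\le\bigl(128ek\,2^{-L}\bigr)^s\le e^{-sL/2}\le\exp\bigl(-rd^{1/120}/2\bigr).\]
So \eqref{condition} holds with $T=1$. Lemma~\ref{gather}, with the network of Step~2 as $N$, leaves error at most $5s$. The total cost is at most $1+4+2\cdot9=23$.

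Finally, $5s\le10rd^{-1/40}\le rd^{-1/50}$.
\end{proof}

For small errors a cruder method is enough, because few repetitions are needed.

\begin{lem}\label{small}
Let $d$ be sufficiently large, and let $r$ be an integer with $1\le r\le2^{d^{1/3}}$. Some standard network of cost $O(\sqrt d)$ on $n$ wires reduces $r$ to an integer less than $r/2$.
\end{lem}

\begin{proof}
Let $\F$ consist of all vectors of error at most $r$. Such a vector is determined by its number of zeros and its misplaced positions, so $|\F|\le(n+1)^{2r+1}\le2^{3r(d+1)}$. Set
\[M=2^{\lceil\sqrt d\rceil},\qquad s=\lceil r/4\rceil,\qquad T=\lceil25\sqrt d\rceil.\]
Then $8M\le n$ and $8er^2/(sM)\le32er/M\le2^{-\sqrt d/2}$. Hence
\[\Bigl(\frac{8er^2}{sM}\Bigr)^{sT}\le2^{-25rd/8},\]
and \eqref{condition} holds. Let $N$ be the bitonic sorter on $8M$ wires, which has cost $O(\sqrt d)$ and may be taken to be standard by Lemma~\ref{basic}(4). Lemma~\ref{gather} with $t=0$ leaves error at most $2(s-1)<r/2$.
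\end{proof}

\begin{thm}\label{answer}
For $n=2^d\ge4$, there is a sorting network of cost $O(d/\log d)$ on $n$ wires. The minimum depth of a shuffle-based sorting network on $n$ wires is
\[\Theta\Bigl(\frac{\log^2n}{\log\log n}\Bigr).\]
\end{thm}

\begin{proof}
The bitonic sorter handles bounded $d$, so let $d$ be large. Every input has error at most $r=n$. While $r\ge2^{d^{1/3}}$, append the network of Lemma~\ref{large} and replace $r$ by $\lfloor rd^{-1/50}\rfloor$. This happens at most $1+50d/\lg d$ times, each at cost at most $23$.

Then append networks from Lemma~\ref{small} until the bound on the error is $0$. This takes at most $d^{1/3}+1$ networks, of total cost $O(d^{5/6})$.

The composition has cost $O(d/\log d)$ and sorts every vector of zeros and ones, so it sorts every input. By Lemma~\ref{routing}, it equals a shuffle-based network of depth $O(d^2/\log d)$. The matching lower bound is Theorem~\ref{lower}.
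\end{proof}

\section{Further directions}

The construction also gives information about networks that are stopped early. This section records that information and some problems that remain.

\subsection{Approximate sorting}\

Theorem~\ref{twopass} shows that two passes leave error $o(n)$ on every input. More passes improve the error geometrically, while a single pass is not enough.

\begin{thm}\label{approximate}
Let $n=2^d\ge4$.
\begin{enumerate}
\item For $0<\varepsilon<1$, there is a network of cost $O(1+\log(1/\varepsilon)/\log d)$, all of whose outputs have error at most $\varepsilon n$.
\item Every network of cost at most $1$ has an output of error at least $n/216$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), it may be assumed that $d$ is large. If $\varepsilon n\ge2^{d^{1/3}}$, apply Lemma~\ref{large} until the bound on the error is at most $\varepsilon n$. Otherwise $\lg(1/\varepsilon)\ge d/2$, and Theorem~\ref{answer} applies.

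For (2), consider the sixteen inputs for which the value entering the pass on a wire depends only on the two coordinates that are treated last. The earlier coordinates have no effect on these inputs. The last two act as $n/4$ networks on four wires, each with at most four comparators and each receiving the same pattern of four bits.

Suppose that the output of one of these small networks depended only on the number of ones in the pattern. Comparators are order-preserving maps, so its five outputs would be nested, and a fixed permutation would turn it into a sorting network. This is impossible, since $2^4<4!$. Thus each small network distinguishes one of the $27$ pairs of patterns having equally many ones.

Some pair is distinguished by at least $n/108$ of the small networks. The two resulting outputs have the same sorted rearrangement and are at distance at least $n/54$. One of them therefore has error at least $n/216$.
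\end{proof}

\subsection{Open questions}\

Random choices enter in two places, namely the permutation $\pi$ in Theorem~\ref{twopass} and the columns in Lemma~\ref{gather}. It would be interesting to make both explicit. No attempt has been made to optimize the constants, and the network improves on the bitonic sorter only for extremely large $n$.

The construction uses unconditional exchanges for routing. One may ask for the minimum depth when they are forbidden, so that every pair receives either a comparator or nothing.

If both the shuffle and its inverse are allowed, then a gap remains between the upper bound of \cite{plaxton} and the lower bound $\Omega(\log n\log\log n/\log\log\log n)$ of \cite{ps2}. It is natural to ask whether counting order-preserving labelings of other products of chains can narrow it.

\end{document}
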